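\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\p}{\partial}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Low friction limit of geometric Kramers-Fokker-Planck operators and Arnold diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article is devoted to the low friction limit $b\to+\infty$ of scalar geometric Kramers-Fokker-Planck operators on closed manifolds, with no assumption on the Hamiltonian flow. The resolvent converges in norm to that of a self-adjoint operator acting on the first integrals of finite energy. On nearly flat tori this limit depends radically on the dimension. For $d=2$ it is continuous at the flat metric, and the diffusion coefficient of the Langevin process is asymptotic to a positive multiple of the inverse friction for every smooth periodic potential. For $d\geq 3$, Arnold diffusion changes the limit at leading order. Along a sequence of amplitudes tending to zero, a generic perturbation produces the limit of an ergodic flow, although invariant tori fill almost all of the phase space. In particular an arbitrarily small change of the flat metric doubles the limiting spectral gap.
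\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and Motivations}
Bismut's hypoelliptic Laplacian \cite{Bis} interpolates between the Hodge Laplacian of a closed Riemannian manifold and its geodesic flow. On functions it generates the Langevin process, and its parameter $b$ is proportional to the inverse of the friction $\gamma$. The limit $b\to0^+$ is well understood since the work of J.M.~Bismut and G.~Lebeau \cite{BiLe}, see also \cite{NSW2}\cite{Wan}. In \cite{NSW}, F.~Nier, X.~Sang and F.~White proved the subelliptic estimates of \cite{Leb} with constants controlled also for $b\to+\infty$, with a view to further developments in that regime. We study here the limit $b\to+\infty$ itself.

Since H.A.~Kramers \cite{Kra}, one expects that at low friction the energy performs a diffusion while all other variables are averaged out. With one degree of freedom this is a theorem \cite{FrWeb}\cite{FrWe}\cite{HaPa}. With several degrees of freedom, averaging principles identify the limit when the flow is ergodic on energy levels or completely integrable. The spectral result of A.~Drouot \cite{Dro} on the cosphere bundle likewise requires an Anosov flow. A flow with a mixed phase space escapes all these results. Even the order of magnitude of the diffusion coefficient $D_\gamma$ in a non separable periodic potential was not known. The law $D_\gamma\sim c/\gamma$ is proved for $d=1$ in \cite{HaPa}, while simulations for $d=2$ suggested $D_\gamma\approx\gamma^{-s}$ with an exponent $s$ that can be smaller than $1$, see \cite{CBY}\cite{PSV}.

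We first show that the limit always exists. It is described by the first integrals which have one derivative in $L^2$. For elliptic operators with a large drift, the role of such first integrals is known from \cite{FaPa}\cite{BHN}\cite{CKRZ}, and Theorem~\ref{th:limit} is a kinetic version of that idea. The real question is to find these first integrals when the phase space is mixed. We answer it for nearly flat tori.

When $d=2$, KAM tori separate the energy levels and produce Lipschitz first integrals. When $d\geq3$ they do not separate, and orbits can drift along resonances, as discovered by V.I.~Arnold \cite{Arn}. The drift takes place in extremely thin layers, so one might expect it to be invisible after averaging. We prove the opposite. These layers contain hypersurfaces, and a function in $H^1$ has a trace on a hypersurface. The drift forces this trace to depend on the energy only, and resonant hypersurfaces are dense.

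The geometric mechanism is Arnold's, and the map $S$ of Subsection~\ref{sec:kick} plays the role of the scattering map of \cite{DLS}. Proposition~\ref{pr:saddle} is a quantitative form of Hopf's argument. That resonances can enhance the effect of noise was observed in physics by J.~Tennyson \cite{Ten}. The theorems on generic Arnold diffusion \cite{BKZ}\cite{KaZh} construct individual orbits, which a Sobolev function does not see, and we do not use them.

\subsection{General Framework}
Let $(Q,g)$ be a closed connected Riemannian manifold of dimension $d\geq2$, let $X=T^*Q$ and $V\in\mathcal C^\infty(Q;\R)$. Let $\Y$ be the Hamilton vector field of $H=\frac12|p|_q^2+V(q)$. We work in $L^2=L^2(X,\mu)$, where $\mu$ is the probability measure proportional to $e^{-H}dq\,dp$, with the operator
\[
K_b=\mathcal N-b\Y,\qquad \mathcal N=-g_{ij}(q)\p_{p_i}\p_{p_j}+p_i\p_{p_i}.
\]
The Langevin process with friction $\gamma=1/b$ has the generator $-\gamma K_b$. Conjugation by $e^{-H/2}$ and the dilation $p\mapsto\sqrt2p$ transform $K_b$ into $2b^2(P_{-,\sqrt2b}+M)$, which is a multiple of a geometric Kramers-Fokker-Planck operator in the sense of \cite{NSW}. Here $M$ is the sum of a constant and a multiple of $\nabla V\cdot\p_p$. We set
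\[
\e(u,v)=\int_X g_{ij}\,\overline{\p_{p_i}u}\,\p_{p_j}v\,d\mu,\qquad \e(u)=\e(u,u),\qquad \|u\|_1^2=\|u\|^2+\e(u).
\]
The space $\mathcal H^1=D(\mathcal N^{1/2})$ has the norm $\|~\|_1$, and $\mathcal H^{-1}$ is its dual.

\begin{definition}
The space of first integrals of finite energy is $\I=\{F\in\mathcal H^1,\ \Y F=0\}$. We call $\Pi$ the orthogonal projection onto its closure in $L^2$, and $K_\infty$ the self-adjoint operator in $\mathrm{Ran}\,\Pi$ associated with the closed form $\e|_{\I}$.
\end{definition}

When $Q=\T^d=\R^d/2\pi\Z^d$ and $\xi\in\R^d$, the velocity $v_\xi=\xi\cdot\p_pH$ has mean zero. The diffusion coefficient in the direction $\xi$ is given by the Green-Kubo formula, and we attach to it a limiting quantity:
\[
D_\gamma(\xi)=\frac1\gamma\langle v_\xi,K_{1/\gamma}^{-1}v_\xi\rangle,\qquad
\mathcal M(\xi)=\sup_{F\in\I\ \mathrm{real}}\ \big(2\langle v_\xi,F\rangle-\e(F)\big).
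\]
For $U\in\mathcal C^\infty(\T^d;\R)$ we consider $H_U=\frac12|p|^2+U(q)a(p)$ in two cases.
\begin{description}
\item[(P)] $a=1$. The metric is the flat one $g_0$, and $V=U$. The limit $U\to0$ includes the high temperature limit.
\item[(G)] $a=\frac12|p|^2$. Then $V=0$ and $g=(1+U)^{-1}g_0$. In this case $U>-1$ is always assumed.
\end{description}
The corresponding objects are written $\I(U)$, $\mathcal M_U$, and so on.

\subsection{Statement of the Main Results}
\begin{theorem}\label{th:limit}
For every $(Q,g,V)$, the operator $K_\infty$ has a compact resolvent, with eigenvalues $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$, and
\[
\lim_{b\to+\infty}\big\|(K_b-z)^{-1}-(K_\infty-z)^{-1}\Pi\big\|_{\mathcal L(L^2)}=0
\]
locally uniformly in $\C\setminus\mathrm{Spec}(K_\infty)$. When $V=0$ the convergence is uniform in every set $\{\mathrm{Re}\,z\leq R,\ \mathrm{dist}(z,\mathrm{Spec}(K_\infty))\geq\delta\}$ with $\delta>0$. When $Q=\T^d$, one has $\lim_{\gamma\to0}\gamma D_\gamma(\xi)=\mathcal M(\xi)$.
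\end{theorem}

Two extreme situations are explicit. On the flat torus, $\I(0)$ consists of functions of $p$. The spectrum of $K_\infty$ is then $\{0,1,2,\ldots\}$, with $\lambda_1=\cdots=\lambda_d=1$, and $\mathcal M_0(\xi)=|\xi|^2$. If instead $V=0$ and the geodesic flow is ergodic on $S^*Q$, then $\I$ consists of functions of $H$. In this case $K_\infty$ is Kramers' energy diffusion and $\lambda_j=2j$.

\begin{theorem}\label{th:KAM}
Let $Q=\T^d$ and $|\xi|=1$.
\begin{description}
\item[a)] In case (P), for every $U$ and every $\delta>0$, one has $\gamma^{-1+\delta}\leq D_\gamma(\xi)\leq\gamma^{-1}$ when $\gamma$ is small enough.
\item[b)] In case (P) with $d=2$, one has $\mathcal M_U(\xi)>0$ for every $U$. Hence $D_\gamma(\xi)\sim\mathcal M_U(\xi)/\gamma$.
\item[c)] In both cases with $d=2$, $\lambda_j(U)\to\lambda_j(0)$ and $\mathcal M_U(\xi)\to1$ as $U\to0$ in $\mathcal C^\infty$.
\end{description}
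\end{theorem}

Thus no exponent $s<1$ occurs for a smooth periodic potential. Our main result says that statement c) fails in the strongest possible way in higher dimension.

\begin{theorem}\label{th:main}
Let $d\geq3$, in case (P) or (G). There is a residual set $\mathcal G\subset\mathcal C^\infty(\T^d;\R)$ such that for every $U\in\mathcal G$ one can find a sequence $\varepsilon_n\to0^+$ with
\[
\lim_{n\to\infty}\lambda_j(\varepsilon_nU)=2j\quad\text{for all }j,\qquad \lim_{n\to\infty}\mathcal M_{\varepsilon_nU}(\xi)=0\quad\text{for all }\xi .
\]
\end{theorem}

For the operator with no potential, which is the main object of \cite{NSW}, the conclusion can be made exact.

\begin{corollary}\label{co:exact}
Let $d\geq3$ and $R>0$. There is an open set of metrics in the conformal class of $g_0$, which has $g_0$ in its $\mathcal C^\infty$ closure, with the following property. For each of these metrics, with $V=0$ and for all large $b$,
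\[
\mathrm{Spec}(K_b)\cap\{\mathrm{Re}\,z\leq R\}=\{0,2,4,\ldots\}\cap[0,R],
\]
and these eigenvalues are algebraically simple.
\end{corollary}

By contrast, every metric on $\T^2$ conformal and close to $g_0$ has two eigenvalues near $1$ for all large $b$.

\subsection{Outline of the article}
Section~\ref{sec:limit} deduces Theorem~\ref{th:limit} from the subelliptic estimates at $b=\pm1$. Section~\ref{sec:stab} studies how first integrals depend on $U$. Theorem~\ref{th:KAM} is proved in Section~\ref{sec:KAM}. Section~\ref{sec:res} is the core of the text. It shows that a very small bump in $U$ makes first integrals asymptotically radial on a resonant hyperplane. Section~\ref{sec:final} concludes with Baire's theorem, and Section~\ref{sec:conseq} contains the proof of Corollary~\ref{co:exact} and comments. An elementary period integral is computed in the Appendix.

\section{Reduction to a self-adjoint operator}\label{sec:limit}
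\subsection{Compactness}
We use the following consequences of \cite[Theorem~1.6 and Proposition~7.2]{NSW}. For fixed $b\neq0$, the operator $K_b$ is essentially maximal accretive on $\mathcal C_0^\infty(X)$. Its closure, still called $K_b$, has a compact resolvent, its adjoint is $K_{-b}$, and $\|(K_b+1-i\tau)^{-1}\|\to0$ as $\tau\to\pm\infty$. The last point holds because the estimate of \cite{NSW} controls the weight $\langle p\rangle_q^2+(|\tau|/\langle p\rangle_q)^{2/3}\geq|\tau|^{1/2}$. By density of $\mathcal C_0^\infty(X)$ in $D(K_b)$,
\begin{equation}\label{eq:ipp}
\mathrm{Re}\,\langle u,K_bu\rangle=\e(u),\qquad \langle F,K_bu\rangle=\e(F,u),\qquad u\in D(K_b),\ F\in\I .
\end{equation}
A function with $\e(u)=0$ and $\Y u=0$ is constant. So the kernels of $K_b$ and $K_\infty$ consist of the constants.

\begin{proposition}\label{pr:comp}
Let $(u_n)$ be bounded in $\mathcal H^1$, and let $\tau_n\in\R$ be such that $(\Y+i\tau_n)u_n$ is bounded in $\mathcal H^{-1}$. If $(\tau_n)$ is bounded, then $(u_n)$ is relatively compact in $L^2$. If $|\tau_n|\to\infty$, then $u_n\to0$ in $L^2$.
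\end{proposition}
\begin{proof}
Set $R_\tau=(K_1+1-i\tau)^{-1}$. By \eqref{eq:ipp}, $\|R_\tau^*h\|_1^2=\mathrm{Re}\,\langle R_\tau^*h,h\rangle$. Hence $R_\tau^*:L^2\to\mathcal H^1$ is compact, with norm at most $\|R_\tau\|^{1/2}$. By duality the same holds for $R_\tau:\mathcal H^{-1}\to L^2$. The distributions $h_n=(K_1+1-i\tau_n)u_n$ are bounded in $\mathcal H^{-1}$, and $u_n=R_{\tau_n}h_n$ because $\mathcal C_0^\infty(X)$ is a core for $K_{-1}$. This gives the second statement. In the first one we may take $\tau_n=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:limit}}
Proposition~\ref{pr:comp} shows that $\I$ embeds compactly in $L^2$, so $K_\infty$ has a compact resolvent. Take $b_n\to+\infty$, points $z_n$ with a bounded real part, and sequences bounded in $L^2$ such that $(K_{b_n}-z_n)u_n=h_n$. By \eqref{eq:ipp}, $(u_n)$ is bounded in $\mathcal H^1$. Therefore
\begin{equation}\label{eq:trans}
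(\Y+i\tau_n)u_n=O(b_n^{-1})\ \text{ in }\mathcal H^{-1},\qquad\tau_n=b_n^{-1}\,\mathrm{Im}\,z_n .
\end{equation}

Suppose first that $z_n\to z\notin\mathrm{Spec}(K_\infty)$. Along a subsequence, $h_n\rightharpoonup h$ and $u_n\to u$ in $L^2$, with $u\in\I$. The second identity in \eqref{eq:ipp} gives $\e(F,u)-z\langle F,u\rangle=\langle F,h\rangle$ for $F\in\I$. This means $u=(K_\infty-z)^{-1}\Pi h$. In particular $\|u_n\|=1$ and $h_n\to0$ cannot hold together. By the Fredholm alternative, $(K_{b_n}-z_n)^{-1}$ exists and is uniformly bounded for large $n$. Since $(K_\infty-z)^{-1}\Pi$ is compact, we also get $u_n-(K_\infty-z_n)^{-1}\Pi h_n\to0$ for every bounded sequence $(h_n)$. This is the locally uniform convergence in norm.

Suppose now that $V=0$ and $|\mathrm{Im}\,z_n|\to\infty$. We claim that $u_n\to0$. If $|\tau_n|\to\infty$, this is Proposition~\ref{pr:comp}. Otherwise $\tau_n\to\tau$ and $u_n\to u$ along a subsequence, with $(\Y+i\tau)u=0$.
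\begin{itemize}
\item If $\tau\neq0$, the restriction of $u$ to almost every level $\{|p|_q=r\}$ is zero or an eigenfunction of the unit speed geodesic flow with the frequency $-\tau/r$. That flow has at most countably many eigenvalues, so $u=0$.
\item If $\tau=0$, then $u\in\I$ and $z_n\langle u,u_n\rangle=\e(u,u_n)-\langle u,h_n\rangle$ is bounded. Again $u=0$.
\end{itemize}
Hence $\|(K_{b_n}-z_n)^{-1}\|\to0$. Accretivity gives the same conclusion when $\mathrm{Re}\,z_n\to-\infty$. The uniform convergence follows.

The convergence of the Riesz projections shows that eigenvalues converge with their algebraic multiplicities. In particular, for large $b$, the only eigenvalue of $K_b$ in a fixed small disc around $0$ is $0$, and it is simple. Since $v_\xi$ has mean zero, Cauchy's formula gives
\begin{equation}\label{eq:cell}
K_b^{-1}v_\xi\to K_\infty^{-1}\Pi v_\xi\quad\text{in }L^2 .
\end{equation}
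Finally $\langle v_\xi,K_\infty^{-1}\Pi v_\xi\rangle=\mathcal M(\xi)$. \qed

\section{First integrals on tori}\label{sec:stab}
From now on $Q=\T^d$. Norms of elements of $\I(U)$ are those associated with $H_U$.

\begin{proposition}\label{pr:stab}
Let $U_n\to U$ in $\mathcal C^3$, and let $F_n\in\I(U_n)$ with $\|F_n\|_1$ bounded. Then $(F_n)$ is bounded in $H^1_{\mathrm{loc}}(X)$. A subsequence converges weakly in $H^1_{\mathrm{loc}}$ to some $F\in\I(U)$, with
\[
F_ne^{-H_{U_n}/2}\to Fe^{-H_U/2}\ \text{ in }L^2(dq\,dp),\qquad \e(F)\leq\liminf\e(F_n).
\]
Consequently $U\mapsto\lambda_j(U)$ is lower semicontinuous.
\end{proposition}
\begin{proof}
Let $\Phi_t$ be the flow of $H_{U_n}$. Since $F_n\circ\Phi_t=F_n$, the derivative of $F_n$ along $(\Phi_t)_*\p_{p_j}$ is $(\p_{p_j}F_n)\circ\Phi_{-t}$. The $q$-component of this vector field is $t\,\p_p\p_{p_j}H_{U_n}+O(t^2)$. For a small fixed $t$, these fields and the $\p_{p_j}$ thus span the tangent space, uniformly on a given compact set. This proves the $H^1_{\mathrm{loc}}$ bound.

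An integration by parts in $p$ gives $\||p|_qF_n\|^2\leq2d\|F_n\|^2+4\e(F_n)$, so no mass escapes to infinity. The convergence follows from Rellich's theorem.

For the last statement, apply this to the first $j+1$ orthonormal eigenfunctions of $K_\infty(U_n)$, along a subsequence where $\lambda_j(U_n)$ tends to a finite limit. Their limits are orthonormal, and the min-max principle applies.
\end{proof}

Such a function $F$ will be called a \emph{limit} of $(\I(U_n))$. Let $\I_{\mathrm{rad}}\subset\I(0)$ be the subspace of functions of $|p|$. The form $\e|_{\I_{\mathrm{rad}}}$ has the simple eigenvalues $2j$, with Laguerre polynomials in $|p|^2/2$ as eigenfunctions.

\begin{proposition}\label{pr:crit}
Let $U_n\to0$ in $\mathcal C^3$, and let $\mathcal J$ be a closed subspace of $\I(0)$ which contains the constants and is stable under complex conjugation. Assume:
\begin{description}
\item[i)] every limit of $(\I(U_n))$ belongs to $\mathcal J$;
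\item[ii)] for every finite dimensional subspace $\mathcal E$ of some dense subspace of $\mathcal J$, and every $\delta>0$, there are linear maps $F\mapsto F_n$ from $\mathcal E$ to $\I(U_n)$, with values supported in a fixed compact set, such that $\limsup\|F_n-F\|_1\leq\delta\|F\|_1$.
\end{description}
Then $\lambda_j(U_n)$ and $\mathcal M_{U_n}(\xi)$ converge to the quantities obtained by replacing $\I$ with $\mathcal J$ in the flat case.
\end{proposition}
\begin{proof}
The lower bound on $\lambda_j(U_n)$ is obtained as in Proposition~\ref{pr:stab}, using i). The upper bound follows from ii) and the min-max principle. Condition ii) also gives the lower bound on $\mathcal M_{U_n}(\xi)$. The maximizer $F_n$ with mean zero in the definition of $\mathcal M_{U_n}(\xi)$ satisfies $\e(F_n)=\langle v_\xi,F_n\rangle$. It is therefore bounded in $\mathcal H^1$, because $\liminf\lambda_1(U_n)\geq1$. Proposition~\ref{pr:stab} and i) give the upper bound.
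\end{proof}

\section{The effect of invariant tori}\label{sec:KAM}
We use the KAM theorem in the form given by J.~P\"oschel \cite[Theorem~A]{Pos}. Let $\Omega\Subset\Omega'$ be bounded open annuli in $\R^d$. For $\kappa>0$ set
\[
\Omega_\kappa=\{\omega\in\Omega,\ |\ell\cdot\omega|\geq\kappa|\ell|^{-d}\text{ for all }\ell\in\Z^d\setminus\{0\}\}.
\]
If a smooth Hamiltonian is close enough to $|p|^2/2$ in $\mathcal C^r(\T^d\times\Omega')$, where $r=r(d)$, there is a $\mathcal C^\infty$ embedding $\mathcal T:\T^d\times\Omega\to\T^d\times\Omega'$ which maps $\T^d\times\{\omega\}$ onto an invariant torus for every $\omega\in\Omega_\kappa$. For fixed $\kappa$, it tends to the identity in $\mathcal C^1$ when the perturbation tends to $0$. Let $\varpi$ be the second component of $\mathcal T^{-1}$. Then
\begin{equation}\label{eq:varpi}
\Y\varpi=0\quad\text{at every point where }\varpi\in\Omega_\kappa .
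\end{equation}
In case (P), the dilation $p\mapsto\lambda p$ maps the orbits of $H_{U/\lambda^2}$ to those of $H_U$. The theorem thus applies to every potential at high energy.

\subsection{Two degrees of freedom}
Identify $\R^2$ with $\C$. Let $G\in\mathcal C_0^\infty(\R^2\setminus\{0\})$, and take an annulus $\Omega$ containing its support. Let $\mathcal A$ be the closed set of angles $\varphi$ such that the ray of direction $e^{i\varphi}$ meets $\Omega$ only at points of $\Omega_\kappa$. Its measure tends to $2\pi$ as $\kappa\to0$. Define a Lipschitz map $\psi$ of the circle by $\psi(0)=0$ and $\psi'=2\pi1_{\mathcal A}/|\mathcal A|$. For small $U$ set
\[
F=G\big(\sqrt{2H_U}\,e^{i\psi(\arg\varpi)}\big),
\]
extended by $0$ outside the range of $\mathcal T$. This function is Lipschitz and compactly supported. Almost everywhere, either $\psi'(\arg\varpi)=0$ or \eqref{eq:varpi} applies. Hence $F\in\I(U)$.

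When first $U\to0$ and then $\kappa\to0$, the argument of $G$ tends uniformly to $p$, and $\psi'(\arg\varpi)\to1$ in $L^2$. Hence $\|F-G\|_1\to0$. Since $\mathcal C_0^\infty(\R^2\setminus\{0\})$ is dense in $\I(0)$, Proposition~\ref{pr:crit} applies with $\mathcal J=\I(0)$. This proves Theorem~\ref{th:KAM}-c).

For b), take $G\geq0$, non zero and supported in $\{\xi\cdot p>0\}$. Apply the construction to $U/\lambda^2$ with $\kappa$ small and $\lambda$ large. After dilation we obtain a non zero $F\in\I(U)$, with $F\geq0$, supported in $\{\xi\cdot p>0\}$. Then $\langle v_\xi,F\rangle>0$, and testing with $tF$ for small $t>0$ gives $\mathcal M_U(\xi)>0$.

\subsection{The exponent in any dimension}
In case (P), set $f=K_b^{-1}v_\xi$ with $b=1/\gamma$. By \eqref{eq:ipp} and an integration by parts,
\[
\gamma D_\gamma(\xi)=\e(f)=\int\xi\cdot\p_pf\,d\mu\leq\e(f)^{1/2}.
\]
This is the upper bound in a). By \eqref{eq:cell}, $\|f\|$ is bounded as $\gamma\to0$. For real $u\in\mathcal C_0^\infty(X)$ we deduce
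\begin{equation}\label{eq:test}
\langle v_\xi,u\rangle=\e(f,u)+b\langle f,\Y u\rangle\leq(\gamma D_\gamma(\xi))^{1/2}\e(u)^{1/2}+C\gamma^{-1}\|\Y u\|.
\end{equation}
Apply the KAM theorem at a fixed high energy. Choose a density point $\omega_0$ of $\Omega_\kappa$ such that $\xi\cdot p>0$ on the corresponding torus. A smooth function which vanishes on a set vanishes to infinite order at its density points. So \eqref{eq:varpi} gives $|\Y\varpi|\leq C_N|\varpi-\omega_0|^N$ for every $N$.

Take $u=\chi((\varpi-\omega_0)/\rho)$ for a non negative bump function $\chi$. Then \eqref{eq:test} yields, for every $N$,
\[
c\rho^d\leq C(\gamma D_\gamma(\xi))^{1/2}\rho^{d/2-1}+C_N\gamma^{-1}\rho^{N+d+1}.
\]
The choice $\rho=\gamma^{1/N}$ gives $\gamma D_\gamma(\xi)\geq c'\gamma^{(d+2)/N}$ for small $\gamma$. This ends the proof of Theorem~\ref{th:KAM}.\qed

\section{A priori estimates near a simple resonance}\label{sec:res}
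\subsection{A small scatterer}
Let $d\geq3$. Fix a smooth non increasing function $\phi$ on $[0,+\infty)$, with $\phi(0)>0$ and $\mathrm{supp}\,\phi\subset[0,1)$. Given a real trigonometric polynomial $U_0$, a point $q_1\in\T^d$ and an integer $m$, we set for small $\sigma>0$
\begin{equation}\label{eq:Usigma}
U_\sigma(q)=\sigma^2U_0(q)+\alpha\,\phi\Big(\frac{|q-q_1|^2}{\sigma^2}\Big),\qquad\alpha=\sigma^m .
\end{equation}
The second term is called the scatterer. For a primitive vector $k\in\Z^d$, put $L=2\pi/|k|$ and $x=k\cdot q/|k|\in\R/L\Z$. Let $[U_0]_k(x)$ be the sum of the Fourier modes of $U_0$ which lie in $\Z k$.

\begin{definition}
The vector $k$ is active if $[U_0]_k$ attains its maximum at a single point of $\R/L\Z$, which is non degenerate and different from $x_1=k\cdot q_1/|k|$.
\end{definition}

\begin{proposition}\label{pr:key}
There is $m_0=m_0(d)\geq4$ such that the following holds for $m\geq m_0$. Let $\sigma_n\to0$ and let $F_0=F_0(p)$ be a limit of $(\I(U_{\sigma_n}))$. Then for every active $k$, the trace of $F_0$ on the hyperplane $k^\perp$ is a function of $|p|$.
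\end{proposition}

The rest of this section is the proof. We drop the index $n$ and write $F$ for the first integrals which converge to $F_0$. By taking real and imaginary parts and composing with $\arctan$, we may assume that they are real and bounded by $2$. They are bounded in $H^1_{\mathrm{loc}}$ by Proposition~\ref{pr:stab}.

\subsection{Use of a normal form}
Let $\Gamma=k^\perp\cap2\pi\Z^d$ and $\T'=k^\perp/\Gamma$. We lift everything to the cyclic cover $\R\times\T'$ of $\T^d$, with the orthogonal decompositions $q=(x,\theta)$ and $p=(y,I)$, where $I\in k^\perp$. We write $q_1=(x_1,\theta_1)$. The deck group is generated by $x\mapsto x+L$ composed with a translation of $\theta$. The trace of $F_0$ is $f_0(I)=F_0(0,I)$.

Fix $R>1$. An integer $N$ will be chosen in Subsection~\ref{sec:end}, and a length $R_1$, independent of $N$, in Subsection~\ref{sec:kick}. Let $\mathcal Z\subset k^\perp$ be the union of
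\begin{itemize}
\item the hyperplanes $\{\ell\cdot I=0\}$, for $\ell\in\Z^d\setminus\Z k$ with $|\ell|\leq N\deg U_0$;
\item the lines spanned by the non zero vectors of $\Gamma$ of length at most $R_1$.
\end{itemize}
Since $d\geq3$, this is a finite union of proper subspaces. We work with $I$ in a small ball $B$ whose closure lies in $\{R^{-1}<|I|<R\}\setminus\mathcal Z$. This ball is shrunk slightly, finitely many times, without further mention.

Perform $N$ steps of the usual averaging procedure (see \cite[Chapter~6]{AKN}) on $H_{\sigma^2U_0}$. Each step solves $p\cdot\p_qG=G'$, where $G'$ is a trigonometric polynomial in $q$ of degree at most $N\deg U_0$ with no mode in $\Z k$. The divisors do not vanish on $\{|y|\leq y_0,\ I\in\overline B\}$ for small $y_0$. On this region we obtain a symplectic map $\Psi=\mathrm{Id}+O(\sigma^2)$, smooth in $\sigma$, such that
\begin{equation}\label{eq:NF}
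H_{U_\sigma}\circ\Psi=\underbrace{\tfrac12(y^2+|I|^2)+\sigma^2Z(x,y,I,\sigma)}_{=H_{\mathrm{mod}}}+W+O(\sigma^{2N}).
\end{equation}
Here $Z$ is smooth, $Z|_{\sigma=0}=a(p)[U_0]_k(x)$, and the remainder is estimated in every $\mathcal C^r$. The term $W=[\alpha a(p)\phi(|q-q_1|^2/\sigma^2)]\circ\Psi$ is supported in $\{|q-q_1|\leq\frac32\sigma\}$, up to deck transformations. From now on $F$ stands for $F\circ\Psi$. It is still bounded in $H^1$ and tends weakly to $F_0$.

Set $y=\sigma\eta$ and $\mathcal P=\frac12\eta^2+Z(x,\sigma\eta,I,\sigma)$. The flow of $H_{\mathrm{mod}}$, called the model flow, is
\begin{equation}\label{eq:model}
\dot x=\sigma\p_\eta\mathcal P,\qquad\dot\eta=-\sigma\p_x\mathcal P,\qquad\dot\theta=I+\sigma^2\p_I\mathcal P,\qquad\dot I=0 .
\end{equation}
At $\sigma=0$, $\mathcal P$ is the pendulum $\frac12\eta^2+a(0,I)[U_0]_k(x)$. For small $\sigma$ it has a saddle point $z_*(I,\sigma)$ near the maximum of $[U_0]_k$. We set
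\[
E=\mathcal P-\mathcal P(z_*),\qquad\omega(I)=I+\sigma^2\p_I\mathcal P(z_*).
\]
The functions $E$ and $I$ are conserved by \eqref{eq:model}. Since $\mathcal P$ is convex in $\eta$, the upper branch of each level $E>0$ is a graph on which $x$ increases along the flow. The two sections
\[
\Sigma^\pm=\{x=x_1\pm2\sigma,\ \eta>0,\ |E|<E_0\},\qquad E_0\text{ small and fixed},
\]
lie on either side of the scatterer and carry the coordinates $(E,\theta,I)$. On them $\eta$ is bounded from below, because $k$ is active.

We write $X\preceq Y$ when $X\leq\sigma^{-C}Y$ for small $\sigma$, with $C$ depending only on $d$ and $m$. How small $\sigma$ must be may depend on all the other parameters, in particular on $N$.

Let $F^\pm$ be the restriction of $F$ to $\Sigma^\pm$. The true flow for times $|\tau|\leq1$ defines a flow box around $\Sigma^\pm$. The derivatives of this chart and of its inverse are $\preceq1$, and $F$ does not depend on $\tau$. Hence
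\begin{equation}\label{eq:H1}
\|F^\pm\|_{H^1(\Sigma^\pm)}\preceq1 .
\end{equation}
A bar denotes the average over $\theta\in\T'$, and we define $f(I)=\overline{F}{}^-(0,I)$. Below, $\|~\|$ is the norm of $L^2(\T'\times B)$ at fixed $E$.

\subsection{Passage near the saddle}
\begin{proposition}\label{pr:saddle}
Let $\vartheta=1/(3d)$, $A\geq1$ and $t=\sigma^A$. If $N$ is large enough, depending on $A$, then
\begin{align}
\frac1t\int_t^{2t}\|\omega\cdot\p_\theta F^\pm\|^2\,dE&\preceq t,\label{eq:fiber}\\
\frac1t\int_t^{2t}\|F^\pm-f\|^2\,dE&\preceq t^\vartheta.\label{eq:flat}
\end{align}
Moreover, for $N$ large enough, $f\to f_0$ in $L^2(B)$ as $\sigma\to0$.
\end{proposition}
\begin{proof}
\textbf{a) Proof of \eqref{eq:fiber}.} For $t/2<E<3t$, the model flow goes from $\Sigma^+$ to the next copy of $\Sigma^-$ without meeting the scatterer. The resulting map is $T_0(E,\theta,I)=(E,\theta+\Theta(E,I),I)$. By the Appendix, it takes a time $O(\sigma^{-1}|\log t|)$, and
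\begin{equation}\label{eq:shear}
\p_E\Theta=-\frac{\omega(I)}{\sigma\Lambda E}+O(\sigma^{-1}|\log E|),
\end{equation}
where $\Lambda>0$ is bounded from above and from below.

In the slow time $\sigma\tau$ and the variables $(x,\eta,\theta,I/\sigma)$, the first and second derivatives of the vector field \eqref{eq:model} are bounded. For small $\sigma$ the bound does not depend on $N$. By Gronwall's inequality, the corresponding map $T$ for the true flow is within $\sigma^{2N}t^{-C'}$ of $T_0$ in $\mathcal C^1$, with $C'$ independent of $N$. For large $N$ this is smaller than any prescribed power of $t$. In particular the Jacobian of $T$ is close to $1$.

Now differentiate the exact identity $F^+=F^-\circ T$ with respect to $E$. With \eqref{eq:shear} we get
\[
|\omega\cdot\p_\theta F^-|\circ T\leq Ct|\log t|\,\big(|\nabla F^+|+|\nabla F^-|\circ T\big).
\]
Since $|\log t|\leq\sigma^{-1}$ for small $\sigma$, the estimate \eqref{eq:fiber} for $F^-$ follows from \eqref{eq:H1}. For $F^+$ use $T^{-1}$.

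\textbf{b) The non zero Fourier modes.} Expand $F^\pm=\sum_\ell F_\ell(E,I)e^{i\ell\cdot\theta}$, so that $|F_\ell|\leq2$. Let $F_>$ be the sum of the modes with $|\ell|>\rho$. By \eqref{eq:H1}, its $L^2(\Sigma^\pm)$ norm is $\preceq\rho^{-1}$, and that of $\p_EF_>$ is $\preceq1$. Hence $\sup_E\|F_>\|^2\preceq\rho^{-1}$.

For $0<|\ell|\leq\rho$, the set $\{I\in B,\ |\ell\cdot\omega(I)|<\delta\}$ has measure $O(\delta)$. Outside this set we use \eqref{eq:fiber}. We obtain
\[
\frac1t\int_t^{2t}\|F^\pm-\overline F{}^\pm\|^2\,dE\preceq\rho^{-1}+\rho^{d-1}\delta+\delta^{-2}t .
\]
For $\rho=t^{-\vartheta}$ and $\delta=t^{1/3}$, the right-hand side is at most $3t^\vartheta$.

\textbf{c) The zero mode.} By \eqref{eq:H1}, $\|\overline F{}^\pm(E,\cdot)-\overline F{}^\pm(0,\cdot)\|^2\preceq|E|$. Away from the scatterer, \eqref{eq:NF} shows that the derivative of $F$ along the model flow is $O(\sigma^{2N})$ in $L^2$. The same holds for $\overline F$, since that flow commutes with the translations of $\theta$. Consider $\overline F$ as a function of $(x,E,I)$ on the upper branch, and integrate along the pendulum orbits. We have $dx\,dy=\sigma^2d\tau\,dE$, and the flight time is $\preceq1$. Therefore
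\begin{equation}\label{eq:zero}
\int_t^{2t}\|\overline F(x,E,\cdot)-\overline F(x',E,\cdot)\|^2\,dE\preceq\sigma^{4N}\leq t^2
\end{equation}
for all $x,x'\in[x_1+2\sigma,x_1-2\sigma+L]$. Taking the two endpoints gives $\|\overline F{}^+(0,\cdot)-f\|^2\preceq t$. With b), this proves \eqref{eq:flat}.

\textbf{d) The limit of $f$.} Take $A$ large, and fix a compact interval $J\subset(x_1,x_1+L)$ which does not contain the maximum point. By c), $f$ differs by $o(1)$ in $L^2(B)$ from the average of $\overline F(x,E,\cdot)$ over $x\in J$ and $t<E<2t$. The points involved satisfy $|y|\leq C\sigma$, and $\p_yF$ is bounded in $L^2$. So this average is within $O(\sqrt\sigma)$ of the average over $x\in J$ of the trace of $\overline F$ on $\{y=0\}$. The latter tends to $f_0$ by compactness of the trace operator.
\end{proof}

\subsection{Crossing the scatterer}\label{sec:kick}
Let $S:\Sigma^-\to\Sigma^+$ be the map given by the true flow across the slab $|x-x_1|\leq2\sigma$. It satisfies $F^-=F^+\circ S$. Let $\eta_1(E,I)>0$ be the value of $\eta$ at $x_1$ on the level $E$ when $\sigma=0$. Choose a smooth orthonormal frame $v_1(I),\ldots,v_{d-2}(I)$ of $k^\perp\cap I^\perp$ over $B$. The points of $\Sigma^-$ which head for the scatterer are parametrized by
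\begin{equation}\label{eq:param}
\theta=\theta_1-s\,\omega(I)+\sigma v_\beta(I),\qquad v_\beta=\sum_{j=1}^{d-2}\beta_jv_j,\qquad|\beta|<\delta_0,\quad|\eta_1s-2|<\delta_0 .
\end{equation}
For small fixed $\delta_0$ the map $(s,\beta)\mapsto\theta$ is injective, with a Jacobian of order $\sigma^{d-2}$.

\begin{proposition}\label{pr:kick}
If $m\geq m_0$, $N$ is large and $\delta_0$ is small, the Jacobian of $S$ tends to $1$ as $\sigma\to0$, and
\begin{align}
E\circ S-E&=\alpha\sigma^{-1}\big(c\,\eta_1(\eta_1s-2)+O(\sigma)\big),\label{eq:dE}\\
I\circ S-I&=\alpha\big(c\,v_\beta(I)+O(\sigma)\big).\label{eq:dI}
\end{align}
The remainders are estimated in $\mathcal C^1$ with respect to $(E,s,\beta,I)$. The factor $c$ is a smooth positive function of $I$ and of $(\eta_1s-2)^2+|\beta|^2$, independent of $\sigma$.
\end{proposition}
\begin{proof}
The crossing time is $4/\eta_1+O(\sigma)$, which is bounded. The derivatives of order $j$ of $W$ are $O(\alpha\sigma^{-j})$. So true and model orbits differ by $O(\alpha\sigma^{-C_0})$ in $\mathcal C^1$, where $C_0$ depends only on $d$. This gives the statement on the Jacobian, since the model map has Jacobian $1$. It also allows us to compute the variations of $I$ and $E$ by integrating
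\[
-\p_\theta W\qquad\text{and}\qquad\p_xE\,\p_yW-\sigma^{-1}\p_\eta E\,\p_xW-\p_IE\cdot\p_\theta W
\]
along the model orbit. After enlarging $C_0$, the error is $O(\alpha^2\sigma^{-C_0}+\sigma^{2N-C_0})$ in $\mathcal C^1$. It is $O(\alpha\sigma)$ for $m\geq m_0=C_0+4$ and $N$ large.

At time $\tau$, the model orbit satisfies
\[
x=x_1-2\sigma+\sigma\eta_1\tau+O(\sigma^2),\qquad\theta=\theta_1+(\tau-s)\omega+\sigma v_\beta+O(\sigma^2).
\]
We choose $R_1$ larger than $1+R\sup(5/\eta_1)$, the supremum being taken over $R^{-1}\leq|I|\leq R$ and $|E|\leq E_0$. Since $\overline B$ avoids $\mathcal Z$, the segment described by $(\tau-s)\omega$ stays at a positive distance from $\Gamma\setminus\{0\}$. Thus the orbit meets the support of $W$ only when $\tau=s+\sigma u$ with $u$ bounded. For these times
\[
\frac{q-q_1}\sigma=\zeta+u(0,I)+O(\sigma),\qquad\zeta=(\eta_1s-2,v_\beta),
\]
and the left-hand side is smooth in $(u,E,s,\beta,I,\sigma)$ up to $\sigma=0$. The vector $\zeta$ is orthogonal to $(0,I)$, and $\Psi=\mathrm{Id}+O(\sigma^2)$. Hence
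\[
-\int\p_qW\,d\tau=\alpha\big(c\,\zeta+O(\sigma)\big),\qquad c=-\frac{2a(0,I)}{|I|}\int_\R\phi'(|\zeta|^2+u^2)\,du .
\]
The factor $c$ is positive for small $\zeta$. The $\theta$-component of this identity is \eqref{eq:dI}. For \eqref{eq:dE}, use its $x$-component together with $\p_\eta E=\eta_1+O(\sigma)$. The two other terms in the variation of $E$ contribute $O(\alpha)$.
\end{proof}

\subsection{End of the proof of Proposition~\ref{pr:key}}\label{sec:end}
We use two scales, $t=\sigma^A$ and $t'=t^{4/\vartheta}$. The exponent $A\geq m$ is chosen large, depending only on $d$ and $m$. Then $N$ is chosen so large that Propositions~\ref{pr:saddle} and~\ref{pr:kick} hold, the former at both scales.

Let $E\in(t,2t)$, $E'\in(t',2t')$, $|\beta|<\delta_0$ and $I\in B$. By \eqref{eq:dE} and the implicit function theorem, there is a unique $s$ for which the point $z=z(E,E',\beta,I)\in\Sigma^-$ given by \eqref{eq:param} satisfies $E(Sz)=E'$. Moreover $\eta_1s-2=O(\sigma)$, together with its derivatives in $I$. By \eqref{eq:dI},
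\begin{equation}\label{eq:drift}
I(Sz)=I+\alpha\,w_\sigma(E,E',\beta,I),\qquad w_\sigma\to w_0=c(|\beta|^2,I)\,v_\beta(I),
\end{equation}
where the convergence is uniform, together with the first derivatives in $I$.

Take $\varphi\in\mathcal C_0^\infty(B)$ and a bounded probability density $\psi$ on $\{|\beta|<\delta_0\}$. Let $\nu$ be the image by $z$ of the measure
\[
\frac{dE}t\,\frac{dE'}{t'}\,\psi(\beta)d\beta\,\varphi(I)dI .
\]
By \eqref{eq:param} and \eqref{eq:dE}, $\nu$ has a density $\preceq(tt')^{-1}$ with respect to $dE\,d\theta\,dI$. In particular $\int F^-d\nu=\int F^+\circ S\,d\nu$. We now replace $F^\pm$ by $f$ on both sides.

The measure $S_*\nu$ also has a density $\preceq(tt')^{-1}$, and it is carried by $\{t'<E<2t'\}$. So \eqref{eq:flat} at the scale $t'$ gives
\[
\int|F^+-f|\circ S\,d|\nu|\preceq t^{-1}(t')^{\vartheta/2}=t .
\]
For $F^-$ we use the one dimensional Sobolev inequality on the segment \eqref{eq:param}, at fixed $(E,\beta,I)$. For every $E'$ it gives
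\[
|F^-(z)-f(I)|^2\leq C\int\big(|F^--f|^2+|\omega\cdot\p_\theta F^-|^2\big)\,ds .
\]
Integrate in $(E,\beta,I)$, and apply \eqref{eq:fiber} and \eqref{eq:flat} at the scale $t$. We obtain $\int|F^--f|\,d|\nu|\preceq t^{\vartheta/2}$. For $A$ large, both errors are $o(\alpha)$. Therefore
\begin{equation}\label{eq:inv}
\int\big[f(I+\alpha w_\sigma)-f(I)\big]\,\frac{dE}t\,\frac{dE'}{t'}\,\psi(\beta)d\beta\,\varphi(I)dI=o(\alpha).
\end{equation}

By \eqref{eq:drift}, the map $I\mapsto I+\alpha w_\sigma$ sends $\varphi\,dI$ to $[\varphi-\alpha\,\mathrm{div}(\varphi w_0)+o(\alpha)]\,dI$, uniformly in the other variables. The function $f$ is bounded and tends to $f_0$ in $L^2(B)$. Dividing \eqref{eq:inv} by $\alpha$ and letting $\sigma\to0$ gives
\[
\iint f_0(I)\,\mathrm{div}_I\big(\varphi\,w_0\big)\,\psi(\beta)\,d\beta\,dI=0 .
\]
Since $\psi$ and $\varphi$ are arbitrary and $c>0$, we conclude that $v_j\cdot\nabla f_0=0$ in $\mathcal D'(B)$ for every $j$.

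It remains to cross $\mathcal Z$. Let $\chi\in\mathcal C_0^\infty((R^{-1},R))$. The function $e\mapsto\int f_0(re)\chi(r)\,dr$ on the unit sphere of $k^\perp$ is locally constant outside $\mathcal Z$. It is the trace of a function in $H^1(S^{d-1})$, so it belongs to $H^{1/2}$. A piecewise constant function with a non zero jump across a hypersurface is not in $H^{1/2}$. The sphere is connected because $d\geq3$, so this function is constant. As $\chi$ and $R$ are arbitrary, $f_0$ depends only on $|I|$.\qed

\section{Final proof of Theorem~\ref{th:main}}\label{sec:final}
For $F\in\I(U)$, let $\mathrm d_U(F)$ be the distance in $L^2(dq\,dp)$ from $Fe^{-H_U/2}$ to the subspace of functions of $|p|$. Set
\[
\Delta(U)=\sup\{\mathrm d_U(F),\ F\in\I(U),\ \|F\|_1\leq1\}.
\]
By Proposition~\ref{pr:stab}, $\Delta$ is upper semicontinuous.

\subsection{Many resonances}
Let $\mathcal J_\ell$ be the space of the $F\in\I(0)$ whose trace on $k^\perp$ is radial for every primitive $k$ with $|k|\leq\ell$. Put $\delta_\ell=\sup\{\mathrm d_0(F),\ F\in\mathcal J_\ell,\ \|F\|_1\leq1\}$.

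\begin{proposition}\label{pr:many}
When $d\geq3$, $\lim_{\ell\to\infty}\delta_\ell=0$.
\end{proposition}
\begin{proof}
By compactness and weak continuity of traces, it suffices to show that every $F\in\bigcap_\ell\mathcal J_\ell$ is radial. The trace of $F\circ O$ on a fixed hyperplane depends continuously on $O\in SO(d)$, and rational hyperplanes are dense. So $F$ is radial on every hyperplane.

By Fubini's theorem, $F(rOe)=F(rOe')$ for almost every $r>0$, $O\in SO(d)$ and $e,e'\in S^{d-2}$. For $d\geq3$ the law of $(Oe,Oe')$ is equivalent to the Lebesgue measure on $S^{d-1}\times S^{d-1}$. Indeed both are rotation invariant, and under both the angle has a positive density on $(0,\pi)$. Hence $F$ is radial.
\end{proof}

\subsection{Baire's argument}
The sets
\[
\mathcal G_n=\{U\in\mathcal C^\infty(\T^d;\R),\ \Delta(\varepsilon U)<1/n\text{ for some }\varepsilon\in(0,1/n)\}
\]
are open, by upper semicontinuity. Let us show that they are dense.

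Fix $n$, a function $U$ and an integer $r$. Choose $\ell$ such that $\delta_\ell<1/n$. Approximate $U$ in $\mathcal C^r$ by a trigonometric polynomial. For each pair $\pm k$ of primitive vectors with $|k|\leq\ell$, add a small positive multiple of $\cos(k\cdot q-\varphi_k)$, where $\varphi_k$ is chosen so that this cosine is maximal at a maximum point of the $k$-th average. This makes that maximum unique and non degenerate, and it changes the other averages in no way. Call the result $U_0$, and choose $q_1$ outside the finitely many hypersurfaces where these maxima are attained. Then all the primitive $k$ with $|k|\leq\ell$ are active.

Take $m\geq\max(m_0,r+3)$ in \eqref{eq:Usigma}. By Proposition~\ref{pr:key}, all the limits of $(\I(U_\sigma))$ as $\sigma\to0$ belong to $\mathcal J_\ell$. With Proposition~\ref{pr:stab} this gives
\[
\limsup_{\sigma\to0}\Delta(U_\sigma)\leq\delta_\ell<1/n .
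\]
Thus $\sigma^{-2}U_\sigma\in\mathcal G_n$ for small $\sigma$, while $\sigma^{-2}U_\sigma\to U_0$ in $\mathcal C^r$. This proves the density.

The set $\mathcal G=\bigcap_n\mathcal G_n$ is therefore residual. For $U\in\mathcal G$ there is a sequence $\varepsilon_n\to0$ with $\Delta(\varepsilon_nU)\to0$. Every limit of $(\I(\varepsilon_nU))$ is then in $\I_{\mathrm{rad}}$, which is condition i) of Proposition~\ref{pr:crit}. Condition ii) is satisfied by the maps $G(|p|^2/2)\mapsto G(H_{\varepsilon_nU})$, with $G\in\mathcal C_0^\infty(\R)$. The eigenvalues of $\e|_{\I_{\mathrm{rad}}}$ are $2j$, and radial functions are orthogonal to $\xi\cdot p$. This ends the proof of Theorem~\ref{th:main}.\qed

\section{Consequences and scope of Theorem~\ref{th:main}}\label{sec:conseq}
\subsection{Proof of Corollary~\ref{co:exact}}
Let $j$ be the number of even integers in $[0,R]$, so that $2j>R$. In case (G), the set of $U$ with $\lambda_j(U)>R$ is open by Proposition~\ref{pr:stab}. By Theorem~\ref{th:main} it has $0$ in its closure. For $U$ in this set, the uniform convergence in Theorem~\ref{th:limit} shows that for large $b$ the eigenvalues of $K_b$ in $\{\mathrm{Re}\,z\leq R\}$ have total algebraic multiplicity at most $j$. On the other hand, since $V=0$, the Laguerre polynomials in $H$ are eigenfunctions of $K_b$ for every $b$, with the eigenvalues $0,2,4,\ldots$ They exhaust this multiplicity.\qed

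\subsection{About the assumptions}
The condition $d\geq3$ is necessary, by Theorem~\ref{th:KAM}-c). Some genericity is necessary as well: if $U$ does not depend on $q^d$, then $p_d$ is an eigenfunction of $K_b$ with the eigenvalue $1$ for every $b$.

The limit $b\to+\infty$ is taken before the limit $\varepsilon_n\to0$, and we give no bound on how large $b$ must be. We do not prove that the convergence in Theorem~\ref{th:main} holds for all $\varepsilon\to0$. Nor do we know whether $\mathcal M_U$ vanishes for a fixed generic potential when $d\geq3$. If it does, Theorem~\ref{th:KAM}-a) shows that $\gamma D_\gamma$ tends to $0$ more slowly than any power of $\gamma$.

\appendix
\section{A period integral near a saddle}
Let $h$ be a smooth function of $(x,\eta,I,\sigma)$. Let $J(E)$ be its integral, with respect to the slow time $\sigma\tau$, along the pendulum orbit of energy $E>0$ from $\Sigma^+$ to the next copy of $\Sigma^-$. We check that, uniformly in $(I,\sigma)$,
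\begin{equation}\label{eq:period}
J(E)=O(|\log E|),\qquad J'(E)=-\frac{h(z_*)}{\Lambda E}+O(|\log E|).
\end{equation}
The part of the orbit outside a fixed neighborhood of $z_*$ contributes a smooth function. Near $z_*$, the Morse lemma with parameters provides coordinates $(u,v)$ with $E=uv$. In these coordinates the orbit lies in $\{u,v>0\}$ and the flow is $u'=\tilde\Lambda u$, $v'=-\tilde\Lambda v$, for a smooth positive function $\tilde\Lambda$. Set $\Lambda=\tilde\Lambda(0,0)$ and write
\[
h/\tilde\Lambda=h(z_*)/\Lambda+uh_1(u)+vh_2(v)+uv\,h_3(u,v)
\]
with smooth $h_1,h_2,h_3$. The contribution of the square $\{u,v\leq\delta\}$ is
\[
\frac{h(z_*)}\Lambda\log\frac{\delta^2}E+\int_{E/\delta}^\delta(h_1+h_2)(u)\,du+E\int_{E/\delta}^\delta h_3\Big(u,\frac Eu\Big)\frac{du}u .
\]
Differentiating this expression gives \eqref{eq:period}. The choice $h=1$ bounds the flight time, and the choice $h=I+\sigma^2\p_I\mathcal P$ gives \eqref{eq:shear}.

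\end{document}
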